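\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\newtheorem{re}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\MW}{\mathcal{MW}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\title{Threshold solutions for the Euler--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
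\maketitle

\begin{abstract}\noindent
We study the gravitational Euler--Poisson system in $\R^N$, $N\ge3$, for a polytropic gas in the mass-supercritical and energy-subcritical range ($6/5<\gamma<4/3$ if $N=3$), at the mass-energy level of the unstable Lane--Emden star. In dimension three, Cheng--Cheng--Lin studied expanding radial solutions below this level. On the level itself, Chen--Lin classified the radial strong solutions that remain a small deformation of the star.

Here we obtain a global classification, for finite-energy weak solutions with no symmetry. There are two special solutions $\cQ^\pm$ that converge exponentially to the star. Up to symmetries, a forward global threshold solution that is less concentrated than the star either disperses or equals $\cQ^-$. If it is more concentrated and has finite second moment, then it equals $\cQ^+$, unless $N=3$ and its gravitational energy exceeds four times that of the star at arbitrarily large times. Rotating stars show that this last case occurs for $\gamma$ close to $4/3$. We also prove a one-pass theorem and a quantitative rigidity estimate slightly above the threshold.

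The special solutions are convergent series in $e^{-e_0t}$, where $e_0$ is the growth rate of the unstable mode. Their uniqueness follows from a relative energy that is coercive across the vacuum boundary. A virial inequality on expanding balls takes the place of the concentration-compactness method, so no well-posedness theory is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Euler--Poisson system for a self-gravitating gas in $\R^N$, $N\ge3$,
\begin{equation}\label{EP}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)=\rho\nabla V_\rho .
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, and $V_\rho=G*\rho$, where $G(x)=c_N|x|^{2-N}$ is the fundamental solution of $-\Delta$. In suitable units, the pressure is
\begin{equation}\label{range}
P(\rho)=\frac{\gamma-1}{\gamma}\rho^\gamma,\qquad \frac{2N}{N+2}<\gamma<\frac{2N-2}{N}.
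\end{equation}
We use throughout the exponents
\[
p=\frac1{\gamma-1},\qquad \theta=\frac{N-2}{N(\gamma-1)},\qquad \beta=2N-2-N\gamma,\qquad \nu=\frac{(N+2)\gamma-2N}{\beta}.
\]
By \eqref{range}, $\frac N{N-2}<p<\frac{N+2}{N-2}$, $1<\theta<2/\gamma$ and $\beta,\nu>0$.

Classical solutions conserve the \emph{mass} $M=\int\rho$, the \emph{momentum} $\Pi=\int\rho u$ and the \emph{energy}
\[
E=K+U-W,\qquad K=\frac12\int\rho|u|^2,\quad U=\frac1\gamma\int\rho^\gamma,\quad W=\frac12\int\rho V_\rho .
\]
The system is invariant under translations in space and time, Galilean boosts, the time reversal $(\rho,u)(t)\mapsto(\rho,-u)(-t)$, and the scaling
\[
(\rho,u)(t,x)\mapsto\big(\lambda^{\frac2{2-\gamma}}\rho,\ \lambda^{\frac{\gamma-1}{2-\gamma}}u\big)\big(\lambda^{\frac1{2-\gamma}}t,\lambda x\big).
\]
The scaling multiplies $M$ by $\lambda^{-\beta/(2-\gamma)}$ and each of $K,U,W$ by $\lambda^{\nu\beta/(2-\gamma)}$. Thus \eqref{range} is the mass-supercritical and energy-subcritical range.

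Since shocks may form, the long-time dynamics has to be studied for weak solutions. For a Lipschitz vector field $\xi$, set
\[
\Gamma(\rho;\xi)=\frac12\iint\nabla G(x-x')\cdot\big(\xi(x)-\xi(x')\big)\rho(x)\rho(x')\,dx\,dx'.
\]
This equals $\int\rho\,\xi\cdot\nabla V_\rho$ for bounded and compactly supported $\rho$, and it is defined whenever $W$ is finite.

\begin{de}\label{def_weak}
A \emph{weak solution} on an interval $I$ is a measurable pair $(\rho,u)$, with $\rho\ge0$ and $\rho\not\equiv0$, defined at every $t\in I$, with the following properties. The quantities $M$, $K$, $U$ are locally bounded on $I$, and for all compactly supported $C^1$ functions $\varphi(t,x)$ and vector fields $\xi(t,x)$,
\begin{align}
\frac d{dt}\int\rho\varphi&=\int\rho(\partial_t\varphi+u\cdot\nabla\varphi),\label{weak1}\\
\frac d{dt}\int\rho u\cdot\xi&=\int\big(\rho u\cdot\partial_t\xi+\rho u\otimes u:\nabla\xi+P(\rho)\dv\xi\big)+\Gamma(\rho;\xi),\label{weak2}
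\end{align}
in integrated form between any two times of $I$.
\end{de}

Weak solutions conserve $M$ and $\Pi$. We will only assume an upper bound on their energy, which is less than any of the usual admissibility conditions. Those conditions do not give uniqueness for the compressible Euler equations, see De Lellis and Sz\'ekelyhidi \cite{DLS}.

We say that a weak solution on $[0,+\infty)$ \emph{disperses} if
\begin{equation}\label{disperse}
\int_1^{+\infty}\int_{|x|\le\Lambda t}\Big(\rho^\gamma+\rho\Big|u-\frac xt\Big|^2\Big)\,dx\,\frac{dt}t<+\infty\qquad\text{for every }\Lambda>0.
\end{equation}
That is, on average in logarithmic time, the pressure vanishes and the velocity approaches that of a free expansion. Dispersion backward in time is defined by time reversal.

The static solutions are the \emph{Lane--Emden stars}. Let $w$ be the radial solution of
\begin{equation}\label{LE}
-\Delta w=w_+^p\quad\text{in }\R^N
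\end{equation}
whose first zero is at $|x|=1$, and let $Q=w_+^p$. Then $w'(r)<0$ for $r>0$, and $w=V_Q-\mu$ for a constant $\mu>0$. Hence $\cQ=(Q,0)$ solves \eqref{EP}. We write $M_*,U_*,W_*,E_*$ for the corresponding values of the functionals. The virial identity (see \eqref{virial} below) gives
\begin{equation}\label{poh}
U_*=\theta W_*,\qquad E_*=(\theta-1)W_*>0.
\end{equation}
The density $Q$ is the \emph{ground state} for the sharp Lane--Emden inequality (see Carlen, Lewin, Lieb and Seiringer \cite{CLLS} and the references there): for $0\le\rho\in L^1\cap L^\gamma$,
\begin{equation}\label{sharp}
\frac{W(\rho)}{W_*}\le\Big(\frac{M(\rho)}{M_*}\Big)^{2-\theta\gamma}\Big(\frac{U(\rho)}{U_*}\Big)^{\theta},
\end{equation}
and equality holds for $\rho\neq0$ if and only if $\rho=\lambda_1Q(\lambda_2(\cdot-y))$ with $\lambda_1,\lambda_2>0$ and $y\in\R^N$. We compare a solution with the star through the quantities
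\[
\ME=\frac{M^\nu}{M_*^\nu E_*}\Big(\sup_{t\in I}E(t)-\frac{|\Pi|^2}{2M}\Big),\qquad
\MW(t)=\frac{M^\nu W(\rho(t))}{M_*^\nu W_*},
\]
which are invariant under scaling and boosts.

The earlier results that we now recall concern $N=3$. Rein \cite{Rein} proved that the star is stable for $\gamma>4/3$, and Lin, Wang and Zhu \cite{LWZ} treated general pressure laws. For $6/5<\gamma<4/3$ there is a growing mode (S.-S.~Lin \cite{SSLin}, Z.~Lin and Zeng \cite{LZ}), and Jang \cite{Jang} proved nonlinear instability; see also Lin and Wu \cite{LW}. Cheng, Cheng and Lin \cite{CCL} found an invariant set below the level of the star. In this set they constructed global radial weak solutions and proved that global strong solutions expand.

At the threshold $\ME=1$, the closest work is that of Chen and Lin \cite{CL}. For a large class of stars, they constructed the local unstable manifold of the radial problem, which for Lane--Emden stars consists of the star and two orbits. They also considered radial strong solutions whose Lagrangian strains stay uniformly small on a time half-line. For these, they proved that the excess energy is comparable to the squared distance to the manifold. Their result does not apply to non-radial solutions, to solutions with shocks, or to solutions far from the star.

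For semilinear dispersive equations, the threshold is understood globally. Duyckaerts and Merle \cite{DM} classified radial threshold solutions of the energy-critical Schr\"odinger equation. The 3d cubic equation was treated by Duyckaerts and Roudenko \cite{DR}, and all intercritical powers by Campos, Farah and Roudenko \cite{CFR}. Nakanishi and Schlag \cite{NS} introduced one-pass theorems to go slightly above the threshold. The purpose of this paper is to obtain a global classification for weak solutions of \eqref{EP}. Our results are as follows.

\begin{teo}[Special solutions]\label{special}
There exist $C,e_0>0$ and two radial classical solutions $\cQ^\pm=(\rho^\pm,u^\pm)$ of \eqref{EP} on $[0,+\infty)$, with compactly supported densities, that have the following properties.
\begin{itemize}
\item They have mass $M_*$ and energy $E_*$, and
\[
\|\rho^\pm(t)-Q\|_{L^\infty}+\|u^\pm(t)\|_{W^{1,\infty}}\le Ce^{-e_0t}\quad\text{for all }t\ge0.
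\]
\item $W(\rho^-)<W_*$. Every extension of $\cQ^-$ to a weak solution on $\R$ with $E\le E_*$ disperses backward in time.
\item $W(\rho^+)>W_*$. If $N\ge4$, then $\cQ^+$ has no extension to a weak solution on $\R$ with $E\le E_*$. If $N=3$, every such extension satisfies $\sup_tW(\rho(t))>4W_*$.
\end{itemize}
\end{teo}

\begin{teo}[Classification]\label{class}
Let $(\rho,u)$ be a weak solution on $[0,+\infty)$ with $\ME\le1$.
\begin{itemize}
\item If $\MW(0)<1$, then either $(\rho,u)$ disperses, or $(\rho,u)=\cQ^-$ up to symmetries.
\item If $\MW(0)=1$, then $(\rho,u)=\cQ$ up to symmetries.
\item If $\MW(0)>1$ and $|x|^2\rho(0)\in L^1$, then either $(\rho,u)=\cQ^+$ up to symmetries, or else $N=3$ and $\limsup_{t\to+\infty}\MW(t)>4$.
\end{itemize}
\end{teo}

Equality up to symmetries means that, after a scaling, a boost and a translation in space and time, the densities and momentum densities agree at all times at which both solutions are defined. This remains true for any continuation of $\cQ^\pm$ to negative times as a regular flow (Definition \ref{def_reg} and Corollary \ref{wsu}). For $N=3$, the solutions $\cQ^\pm$ are the time reversals of the two local orbits of \cite{CL}. The new parts of Theorem \ref{special} in that dimension are the assertions about their extensions.

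Theorem \ref{class} rests on the next result, which also allows energies above the threshold.

\begin{teo}[Dynamics near the threshold]\label{near}
There exist $\delta_*,\varepsilon_*,C>0$ with the following property. Let $(\rho,u)$ be a weak solution on $[0,+\infty)$ with $M=M_*$, $\Pi=0$ and $E(t)\le E_*+\varepsilon$ for all $t$, where $0\le\varepsilon\le\varepsilon_*$.
\begin{enumerate}
\item[(i)] Either $(\rho,u)$ disperses, or $W(\rho(t))\ge W_*-\delta_*$ for all large $t$.
\item[(ii)] Suppose that $|W(\rho(t))-W_*|\le\delta_*$ for all $t\ge0$. Then there are a $C^1$ path $y(t)$ and a solution $(\bar\rho,\bar u)$, equal to $\cQ$ or to $\cQ^\pm(\cdot+t_0)$ with $t_0\ge0$, such that for all $t\ge0$
\[
\|\rho(t,\cdot+y(t))-\bar\rho(t)\|_{L^1\cap L^\gamma}^2+\int\rho(t,x)\,|u(t,x)-\bar u(t,x-y(t))|^2\,dx+|y'(t)|\le C\varepsilon .
\]
\end{enumerate}
\end{teo}

For $N\ge4$, the last part of Theorem \ref{class} says that all solutions of that type other than $\cQ^+$ break down in finite time, as they do for the Schr\"odinger equation. In dimension three this is false.

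\begin{prop}\label{rot}
Let $N=3$ and let $\gamma<4/3$ be close enough to $4/3$. There is a steady, rigidly rotating solution of \eqref{EP} with compactly supported density such that $\ME=1$ and $\MW>4$.
\end{prop}

Two obstacles prevent a direct use of the semilinear arguments. The first is that there is no flow on the energy space, hence no perturbation theory and no profile decomposition for solutions. We use instead a virial inequality on balls of radius $\Lambda t$ (Lemma \ref{lem_vir}). The functional is a fluid version of the propagation observables of Graf \cite{Graf}, and we absorb the exterior error by smallness of the exterior mass, as Ogawa and Tsutsumi \cite{OT} did. We show that the sharp constant in \eqref{sharp} survives this localization, with an error that is integrable in time. The inequality yields both dispersion and a one-pass theorem, and it requires no moment assumption.

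The second obstacle is the vacuum boundary, where the pressure is not a smooth function of the density and the system degenerates. As in \cite{DM,CFR}, we expand in powers of $e^{-e_0t}$ and measure the perturbation relative to the ground state, so that the non-polynomial power becomes analytic. Here this is done in Lagrangian variables. The series converges because the resolvent gains two derivatives, a fact that is also the basis of the construction in \cite{CL}. For uniqueness, we continue the enthalpy of $\cQ^\pm$ by negative values into the vacuum and use the relative energy method of Dafermos \cite{Daf}; see Luo, Xin and Zeng \cite{LXZ} for its use with a physical vacuum. Coercivity is proved by convex duality, as in \cite{LWZ}. As in \cite{CL}, we compare with an exact trajectory, so that the error terms contain only its exponentially small velocity gradient.

\begin{re}\label{re_rate}
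In the dispersive alternative of Theorems \ref{class} and \ref{near}, suppose also that $|x|^2\rho(0)\in L^1$ and that $E$ is nonincreasing. Then Proposition \ref{prop_disp} gives, for large $t$,
\begin{equation}\label{rate}
\int\Big(\rho^\gamma+\rho\Big|u-\frac xt\Big|^2\Big)dx\le Ct^{-\min\{2,\,N(\gamma-1)\}}.
\end{equation}
\end{re}

\begin{re}
The theorems hold for every weak solution, however it is constructed. We do not prove that global weak solutions exist for general data, or that $\cQ^-$ extends to $\R$. Nor do we decide whether $\cQ^+$ collapses when $N=3$; the question of collapse from data near the star is raised in \cite{LW}.
\end{re}

\begin{re}\label{re_norm}
After a boost and a scaling, $\Pi=0$ and $M=M_*$. We call such a solution \emph{normalized}. For it, $\ME\le1$ means that $E(t)\le E_*$ for all $t$, and $\MW=W/W_*$. Property \eqref{disperse} is preserved by boosts, scalings and translations.
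\end{re}

\section{Notation and preliminaries}

We write $B_r$ for the ball of radius $r$ centered at the origin, $b_\pm=\max\{\pm b,0\}$, and $2^*=\frac{2N}{N-2}$. Implicit constants depend only on $N$ and $\gamma$ unless we say otherwise. We fix a smooth function $\eta:[0,+\infty)\to[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,+\infty)$, and we set
\[
\Xi(x)=x\,\eta(|x|).
\]

For a signed density $\sigma\in L^1\cap L^\gamma$ we have $W(\sigma)=\frac12\|V_\sigma\|_{\dot H^1}^2$, so $W^{1/2}$ is a Hilbert norm. Since $|x||\nabla G|=(N-2)G$, \eqref{sharp} gives
\begin{equation}\label{Gamma}
|\Gamma(\sigma;\xi)|\lesssim\|\nabla\xi\|_{L^\infty}W(|\sigma|)\lesssim\|\nabla\xi\|_{L^\infty}\|\sigma\|^2_{L^1\cap L^\gamma}.
\end{equation}
By a cutoff and dominated convergence, \eqref{weak1} and \eqref{weak2} hold for all $C^1$ test functions that are bounded together with their first derivatives. Constant test functions give the conservation of $M$ and $\Pi$.

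For a normalized solution we set
\[
d(t)=W_*-W(\rho(t)).
\]
The bound $E\le E_*+\varepsilon$ then reads
\begin{equation}\label{KU}
K+U\le U_*+\varepsilon-d.
\end{equation}

\begin{lemma}\label{lem_split}
For every $\kappa>0$ there is $G_\kappa\in C_c^\infty(\R^N)$ such that, for all $\sigma\in L^1\cap L^\gamma$,
\[
W(\sigma)\le\kappa\|\sigma\|^2_{L^1\cap L^\gamma}+\|\sigma\|_{L^1}\|G_\kappa*\sigma\|_{L^\infty}.
\]
\end{lemma}
\begin{proof}
By \eqref{range}, $q=\frac{\gamma}{2(\gamma-1)}$ lies in $(1,\frac N{N-2})$. Cutting off $G$ near zero and near infinity, we write it as the sum of a function $G_\kappa\in C_c^\infty$, a function that is small in $L^q$, and a function that is small in $L^\infty$. Since $\frac1q+\frac2\gamma=2$, Young's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem_cont}
For any weak solution, $t\mapsto\rho(t)$ is continuous in the norm $W^{1/2}$. For normalized solutions with $E\le E_*+1$, the function $t\mapsto\min\{W(\rho(t)),2W_*\}$ has a modulus of continuity that depends only on $N$ and $\gamma$.
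\end{lemma}
\begin{proof}
By \eqref{weak1},
\[
\|G_\kappa*(\rho(t)-\rho(t'))\|_{L^\infty}\le|t-t'|\,\|\nabla G_\kappa\|_{L^\infty}\sup_{[t,t']}(2MK)^{1/2}.
\]
By Lemma \ref{lem_split}, on an interval where $M+K+U$ is bounded, $\rho$ has a modulus of continuity that depends only on the bound. By \eqref{KU}, the bound is universal on any interval where $W\le2W_*$.
\end{proof}

The following lemma is an instance of the concentration-compactness principle of Lions \cite{Lions}. We include a proof in the Appendix.

\begin{lemma}\label{lem_cc}
Let $\rho_k\ge0$ satisfy $M(\rho_k)=M_*$, $\limsup U(\rho_k)\le U_*$ and $W(\rho_k)\to W_*$. Then $\inf_yW(\rho_k(\cdot+y)-Q)\to0$.
\end{lemma}

\section{The linearized equation}

\subsection{The linearized operator}

Let $a=pw_+^{p-1}$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2_a=L^2(B_1,a\,dx)$. The second variation of the energy is governed by the operator
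\[
Tf=G*(af).
\]
It is compact and self-adjoint on $L_a^2$, and
\begin{equation}\label{Tdual}
\langle f,\psi\rangle=(Tf,\psi)_{\dot H^1}\qquad\text{for }f\in L^2_a,\ \psi\in\dot H^1.
\end{equation}
The next lemma is known (see \cite{LZ,CLLS}). We give a proof, which applies to all $1<p<\frac{N+2}{N-2}$.

\begin{lemma}\label{lem_T}
The operator $T$ has at most one eigenvalue larger than $1$, counted with multiplicity, and $\ker(T-1)=\operatorname{span}\{\partial_1w,\dots,\partial_Nw\}$.
\end{lemma}
\begin{proof}
An eigenfunction with eigenvalue $\lambda\ge1$ extends to a solution $\phi\in\dot H^1$ of $-\Delta\phi=\lambda^{-1}a\phi$. We decompose it into spherical harmonics. Recall that if a Schr\"odinger equation has a positive solution in an open set, then its quadratic form is nonnegative on functions vanishing at the boundary of that set.

Differentiating \eqref{LE}, we see that $-w'>0$ solves the radial equation for harmonics of degree one with $\lambda=1$. Hence
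\[
\int_0^{+\infty}\Big(\phi'^2+\frac{N-1}{r^2}\phi^2-a\phi^2\Big)r^{N-1}dr\ge0
\]
for radial $\phi\in\dot H^1$. A component of degree $\ell\ge1$ can therefore be nonzero only if $\ell=1$ and $\lambda=1$. It is then a multiple of $w'$, by uniqueness of the solution that is regular at the origin.

For the radial component, consider $w_0=\frac2{p-1}w+rw'$, which solves $-\Delta w_0=aw_0$ by scaling. It tends to a negative constant at infinity, so $1$ is not a radial eigenvalue. We claim that $w_0$ has exactly one zero. It is negative for $r\ge1$. For $0<r<1$, Pohozaev's identity reads
\[
r^N\Big(w'^2+\frac{2w^{p+1}}{p+1}\Big)+(N-2)r^{N-1}ww'=\Big(\frac{2N}{p+1}-N+2\Big)\int_0^rw^{p+1}\tau^{N-1}d\tau>0.
\]
Therefore $k=-rw'/w$ satisfies
\[
rk'=k^2-(N-2)k+r^2w^{p-1}>k^2-(N-2)k+\tfrac2{p+1}r^2w^{p-1}>0.
\]
So $k$ increases from $0$ to $+\infty$, and $w_0$ vanishes at a single radius $r_0$. Consequently $\int(|\nabla\phi|^2-a\phi^2)\ge0$ for radial $\phi\in\dot H^1$ with $\phi(r_0)=0$. If there were two independent radial eigenfunctions with eigenvalues larger than $1$, a nontrivial combination would vanish at $r_0$ and make this integral negative.
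\end{proof}

We next consider radial displacements $x\mapsto x\,\zeta(|x|^2)$. For functions of $s=|x|^2$, a prime denotes the derivative in $s$. Let $\omega(s)=w(\sqrt s)$. By \eqref{LE},
\[
\omega'(s)=-\frac12\int_0^1Q(\tau\sqrt s)\,\tau^{N-1}d\tau .
\]
Thus $\omega\in C^1[0,+\infty)$ and $\omega'<0$. Moreover, $\omega(1)=0$ and $\omega$ is smooth on $[1,+\infty)$. Let $X$ be the Banach space of all $\zeta\in C^1[0,1]\cap C^2(0,1)$ such that $s(1-s)\zeta''\to0$ at both endpoints, with the norm
\[
\|\zeta\|_X=\|\zeta\|_{C^1}+\|s(1-s)\zeta''\|_{L^\infty}.
\]
We always extend $\zeta\in X$ to $[0,+\infty)$ by
\begin{equation}\label{ext}
\zeta(s)=\eta(s)\big(\zeta(1)+(s-1)\zeta'(1)\big),\qquad s>1.
\end{equation}
The operator of radial pulsations is $\cL=\cL_0+2\beta\omega'$, where
\[
\cL_0\zeta=-4(\gamma-1)s\omega\zeta''-\big(2(\gamma-1)(N+2)\omega+4\gamma s\omega'\big)\zeta'.
\]
On $(0,1)$ we have $\cL_0\zeta=-4(\gamma-1)\varrho^{-1}(s\omega\varrho\zeta')'$, with $\varrho=s^{N/2}\omega^p$.

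\begin{lemma}\label{lem_L}
There exist $e_0>0$ and $Z\in X\setminus\{0\}$, with $Z\le0$ on $[0,1]$, such that $\cL Z=-e_0^2Z$ on $[0,1]$. For integers $k\ge2$, the operators $\cL+k^2e_0^2:X\to C[0,1]$ are invertible, and their inverses are bounded uniformly in $k$.
\end{lemma}
\begin{proof}
The kernel of $\cL_0:X\to C[0,1]$ consists of the constants, and $\int_0^1\varrho\,\cL_0\zeta=0$ for all $\zeta\in X$. Conversely, if $f\in C[0,1]$ and $\int_0^1\varrho f=0$, then $\cL_0\zeta=f$ is solved by
\[
4(\gamma-1)\zeta'=-\frac1{s\omega\varrho}\int_0^s\varrho f=\frac1{s\omega\varrho}\int_s^1\varrho f .
\]
This function has finite limits at both endpoints. By the equation, so does $s\omega\zeta''$, and those limits are zero because $\zeta'$ is bounded. Hence $\zeta\in X$, and $\cL_0$ is Fredholm of index zero. Since $X$ embeds compactly in $C[0,1]$, the same holds for $\cL+\lambda$, for every $\lambda$.

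At a maximum point of $\zeta\in X$ we have $\cL_0\zeta\ge0$. This is also true at the endpoints, where $\cL_0\zeta$ is a positive multiple of $-\zeta'(0)$ and of $\zeta'(1)$, respectively. Let $\lambda_0=4\beta\|\omega'\|_{C[0,1]}$. It follows that for $\lambda\ge\lambda_0$ the operator $\cL+\lambda$ is invertible, that its inverse preserves positivity, and that $\zeta=(\cL+\lambda)^{-1}f$ satisfies $\lambda\|\zeta\|_{L^\infty}\le2\|f\|_{L^\infty}$. Consequently
\[
\|\zeta\|_X\lesssim\|\cL_0\zeta\|_{L^\infty}+\|\zeta\|_{L^\infty}\lesssim\|f\|_{L^\infty},\qquad\text{uniformly in }\lambda\ge\lambda_0 .
\]

The operator $(\cL+\lambda_0)^{-1}$ is compact and positive on $C[0,1]$. Its spectral radius is positive, because $(\cL+\lambda_0)^{-1}1\ge1/\lambda_0$. By the Krein--Rutman theorem, the spectral radius is an eigenvalue, with an eigenfunction $-Z\ge0$. Thus $\cL Z=\lambda_1Z$, and $\cL$ has no real eigenvalue below $\lambda_1$. Integrating against $\varrho$ gives $\lambda_1\int\varrho Z=2\beta\int\varrho\omega'Z$, so $\lambda_1=-e_0^2<0$. The finitely many operators $\cL+k^2e_0^2$ with $k\ge2$ and $k^2e_0^2<\lambda_0$ are injective, hence invertible.
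\end{proof}

We set $\cY(x)=xZ(|x|^2)$, a $C^1$ field supported in $B_2$. Let $\xi=x\zeta(|x|^2)$ be one of the two fields $\cY$ and $\Xi$, and define
\begin{equation}\label{gxi}
w_\xi=-\xi\cdot\nabla w-(\gamma-1)w\dv\xi,\qquad g_\xi=Tw_\xi-w_\xi\quad\text{on }\R^N .
\end{equation}
Then $aw_\xi=-\dv(Q\xi)$. Since $Q\xi$ is a radial field, $\nabla Tw_\xi=Q\xi$, and $Tw_\xi=0$ outside $B_1$. Hence $g_\xi\in C^1_c(\R^N)$. Using $Q=-4s\omega''-2N\omega'$, we find
\begin{equation}\label{gradg}
\nabla g_\xi=x\Big(Q\zeta+4(s\omega'\zeta)'+2(\gamma-1)\big(\omega(N\zeta+2s\zeta')\big)'\Big)=-x\,\cL\zeta .
\end{equation}
The function $\cL Z+e_0^2Z$ is continuous, vanishes outside $[1,3]$, and is smooth on $[1,3]$. Also $\cL1=2\beta\omega'$. Therefore
\begin{equation}\label{gY}
|\nabla g_\cY-e_0^2\cY|\lesssim w_-\ \text{ in }\R^N,\qquad \nabla g_\Xi=-\beta\nabla w\ \text{ in }B_2 .
\end{equation}
In both cases it follows that
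\begin{equation}\label{negdir}
\langle(T-1)w_\xi,w_\xi\rangle=\int Q\,\xi\cdot\nabla g_\xi>0.
\end{equation}

For $\rho\ge0$ and $b\in\R$, let
\[
h(\rho\,|\,b)=\frac{\rho^\gamma}\gamma+\frac{b_+^{p+1}}{p+1}-\rho b .
\]
The exponents $\gamma$ and $p+1$ are conjugate, so $h\ge0$, with equality exactly when $\rho=b_+^p$. The following coercivity estimate places no restriction on the support or on the pointwise size of $\rho$.

\begin{lemma}\label{lem_coerc}
There exist $\kappa_0,c,C>0$ with the following property. Let $\xi\in\{\cY,\Xi\}$, let $\|\bar w-w\|_{L^\infty}\le\kappa_0$, and let $0\le\rho\in L^1\cap L^\gamma$. If $\sigma=\rho-\bar w_+^p$ satisfies $W(\sigma)\le\kappa_0$, then
\[
\int h(\rho\,|\,\bar w)\ge(1+c)W(\sigma)-C\Big(\int\sigma g_\xi\Big)^2-C\Big|\int\sigma\,\Xi\Big|^2 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal N=\operatorname{span}\{g_\xi,\Xi_1,\dots,\Xi_N\}\subset C^1_c$, and let $\mathcal B(f)=\langle(T-1)f,f\rangle$.

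\emph{Step 1. A spectral gap on $\mathcal N^\perp$.} By \eqref{negdir} and Lemma \ref{lem_T}, $T$ has exactly one eigenvalue above $1$. Let $f_1$ be its eigenfunction. On $f_1^\perp$ we have $\mathcal B\le0$, with equality only on $\ker(T-1)$. In particular $\langle w_\xi,f_1\rangle\neq0$.

Suppose that $f\in L^2_a$ is orthogonal to $\mathcal N$ and that $\mathcal B(f)\ge0$. Choose $\tau$ with $f+\tau w_\xi\perp f_1$. Since $f\perp g_\xi$,
\[
0\ge\mathcal B(f+\tau w_\xi)=\mathcal B(f)+\tau^2\mathcal B(w_\xi).
\]
Hence $\tau=0$ and $f\in\ker(T-1)$. As $\langle\partial_jw,\Xi_k\rangle=\int x_k\partial_jQ=-M_*\delta_{jk}$, we get $f=0$. Since $T$ is compact, there is $c_1\in(0,1)$ such that $\langle Tf,f\rangle\le(1-c_1)\langle f,f\rangle$ on $\mathcal N^\perp$.

\emph{Step 2. Duality.} Let $\psi=V_\sigma$. Choose $k\in\mathcal N$, with coefficients $O(\|\psi\|_{\dot H^1})$, such that $\phi=\psi+k$ is orthogonal to $\mathcal N$ in $L^2_a$. By \eqref{Tdual},
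\[
\langle\phi,\phi\rangle=\langle\phi,\psi\rangle\le\langle T\phi,\phi\rangle^{1/2}\|\psi\|_{\dot H^1}.
\]
Step 1 then gives $\int a\phi^2\le(1-c_1)\|\psi\|^2_{\dot H^1}$.

Let $\bar\rho=\bar w_+^p$. The pointwise inequality $h(\rho\,|\,\bar w+\phi)\ge0$ can be written as
\[
h(\rho\,|\,\bar w)\ge\sigma\phi-h(\bar\rho\,|\,\bar w+\phi)=\sigma\phi-p\,\phi^2\int_0^1(1-\tau)(\bar w+\tau\phi)_+^{p-1}d\tau .
\]
Given $\kappa>0$, if $\kappa_0$ is small then the subtracted term is at most
\[
\tfrac12a\phi^2+\kappa\phi^2\one_{B_2}+C_\kappa|\phi|^{2^*}.
\]
Where $|\phi|$ is small, this holds because $b_+^{p-1}$ is locally uniformly continuous and $w\le w(2)<0$ outside $B_2$. Elsewhere it holds because $2<p+1<2^*$. We integrate and use $\int\sigma\psi=\|\psi\|_{\dot H^1}^2$ and Sobolev's inequality, to get
\[
\int h(\rho\,|\,\bar w)\ge\Big(\frac{1+c_1}2-C\kappa-CC_\kappa\|\psi\|_{\dot H^1}^{2^*-2}\Big)\|\psi\|_{\dot H^1}^2-C\|\psi\|_{\dot H^1}\Big(\Big|\int\sigma g_\xi\Big|+\Big|\int\sigma\Xi\Big|\Big).
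\]
Since $\|\psi\|^2_{\dot H^1}=2W(\sigma)$, the lemma follows by choosing first $\kappa$ and then $\kappa_0$ small.
\end{proof}

\subsection{Estimates on the relative energy}

We compare weak solutions with classical solutions whose enthalpy $\bar\rho^{\gamma-1}$ has been continued by negative values into the vacuum.

\begin{de}\label{def_reg}
A \emph{regular flow} on $I$ is a pair $(\bar w,\bar u)\in C^1(I\times\R^N)$ with the following properties. On each compact subinterval of $I$, it equals $(w,0)$ outside a fixed ball and, with $\bar\rho=\bar w_+^p$ and $\bar V=V_{\bar\rho}$,
\begin{equation}\label{reg}
\begin{gathered}
\partial_t\bar w+\bar u\cdot\nabla\bar w+(\gamma-1)\bar w\dv\bar u=0,\\
\partial_t\bar u+\bar u\cdot\nabla\bar u+\nabla(\bar w-\bar V)=f,\qquad|f|\le L(t)\,\bar w_-,
\end{gathered}
\end{equation}
for a bounded function $L$.
\end{de}

Then $(\bar\rho,\bar u)$ is a classical solution of \eqref{EP}. The pair $(w,0)$ is a regular flow. Given a weak solution $(\rho,u)$, we write $\sigma=\rho-\bar\rho$ and $v=u-\bar u$, and we define
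\[
\cD=\int\Big(\frac12\rho|v|^2+h(\rho\,|\,\bar w)\Big),\qquad\cH=\cD-W(\sigma).
\]
Expanding, we find $\cH=E+\cJ$, where
\begin{equation}\label{defJ}
\cJ=\int\rho\Big(\frac12|\bar u|^2-u\cdot\bar u+\bar V-\bar w\Big)+\int P(\bar\rho)-W(\bar\rho).
\end{equation}
For the flow $(w,0)$ we write $\cD_0$ in place of $\cD$. In that case $\cJ$ depends only on $M$, and $\cH$ vanishes at $\cQ$. Thus
\begin{equation}\label{D0}
\cJ=-E_*\quad\text{and}\quad\cD_0-W(\rho-Q)=E-E_*\qquad\text{if }M=M_* .
\end{equation}

\begin{lemma}\label{lem_rel}
Suppose that $(\bar w,\bar u)=(w,0)$ outside $B_R$, where $R\ge2$. Then
\begin{equation}\label{dist}
\|\sigma\|^2_{L^1\cap L^\gamma}+\|\rho v\|_{L^1}^2+\int\rho(1+|v|)\bar w_-+\int_{|x|\ge R}\rho(1+|u|^2)\lesssim\cD .
\end{equation}
Moreover, $\cJ$ is locally absolutely continuous and
\begin{equation}\label{dJ}
|\cJ'|\lesssim\big(\|\nabla\bar u\|_{L^\infty}+L\big)\,\cD .
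\end{equation}
The constants depend on upper bounds for $R$, $\|\bar w\|_{L^\infty}$, $M$ and $U$.
\end{lemma}
\begin{proof}
We have $h(\rho\,|\,\bar w)=h(\rho\,|\,\bar w_+)+\rho\bar w_-$. Since $\gamma<2$, Taylor's formula gives $h(\rho\,|\,\bar w_+)\gtrsim\sigma^2(\bar\rho+|\sigma|)^{\gamma-2}$. By H\"older's inequality,
\[
\|\sigma\|_{L^\gamma}^2\le\big\|\bar\rho+|\sigma|\big\|_{L^\gamma}^{2-\gamma}\int\sigma^2(\bar\rho+|\sigma|)^{\gamma-2}\lesssim\cD .
\]
The function $\bar w_-$ is bounded, and it is bounded away from zero outside $B_R$. This gives the bounds for the two integrals in \eqref{dist}, and then for $\|\sigma\|_{L^1}$. The bound for $\rho v$ is the Cauchy--Schwarz inequality.

We now differentiate \eqref{defJ}, using \eqref{weak1}, \eqref{weak2} and \eqref{reg}:
\begin{align*}
\frac d{dt}\int\rho\Big(\frac{|\bar u|^2}2-u\cdot\bar u\Big)&=-\int\rho v\cdot\big(v\cdot\nabla\bar u+f+\nabla(\bar V-\bar w)\big)-\int P(\rho)\dv\bar u-\Gamma(\rho;\bar u),\\
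\frac d{dt}\int\rho(\bar V-\bar w)&=\int\rho\big(v\cdot\nabla(\bar V-\bar w)+\partial_t\bar V+\bar u\cdot\nabla\bar V+(\gamma-1)\bar w\dv\bar u\big),\\
\frac d{dt}\Big(\int P(\bar\rho)-W(\bar\rho)\Big)&=-(\gamma-1)\int P(\bar\rho)\dv\bar u-\Gamma(\bar\rho;\bar u).
\end{align*}
The continuity equation for $\bar\rho$ gives
\[
(\partial_t\bar V+\bar u\cdot\nabla\bar V)(x)=\int\nabla G(x-x')\cdot(\bar u(x)-\bar u(x'))\bar\rho(x')\,dx',
\]
so the gravitational terms add up to $-\Gamma(\sigma;\bar u)$. Since $P(\bar\rho)=\bar w_+^{p+1}/(p+1)$, we obtain
\[
\cJ'=-\int\big(\rho v\otimes v:\nabla\bar u+(\gamma-1)h(\rho\,|\,\bar w)\dv\bar u+\rho v\cdot f\big)-\Gamma(\sigma;\bar u).
\]
Now \eqref{dJ} follows from \eqref{Gamma} and \eqref{dist}.
\end{proof}

\begin{cor}\label{wsu}
Suppose that a weak solution and a regular flow on $I$ satisfy $(\rho,\rho u)=(\bar\rho,\bar\rho\bar u)$ at some $t_0\in I$, and that $E(t)\le E(t_0)$ on $I$. Then $(\rho,\rho u)=(\bar\rho,\bar\rho\bar u)$ on all of $I$.
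\end{cor}
\begin{proof}
We work on a compact subinterval, on which the constants may depend. Since $\cH(t_0)=0$, \eqref{dJ} gives $\cH(t)\le C|\int_{t_0}^t\cD|$. We have $\rho u-\bar\rho\bar u=\rho v+\sigma\bar u$, so \eqref{weak1} and \eqref{dist} give $\|G_\kappa*\sigma(t)\|_{L^\infty}\le C_\kappa|\int_{t_0}^t\cD^{1/2}|$. By Lemma \ref{lem_split} with $\kappa$ small,
\[
W(\sigma(t))\le\frac12\cD(t)+C\Big|\int_{t_0}^t\cD\Big| .
\]
Hence $\cD(t)\le C|\int_{t_0}^t\cD|$, and $\cD=0$ by Gronwall's lemma.
\end{proof}

\section{Construction of special solutions}

We look for solutions in which the particle that sits at $x$ in the star is moved to $x(1+\zeta(t,|x|^2))$. The Jacobian of this map is
\[
J=(1+\zeta)^{N-1}(1+\zeta+2s\zeta').
\]
As we verify in Proposition \ref{prop_flow}, the system \eqref{EP} then becomes
\begin{equation}\label{lag}
\partial_t^2\zeta+\mathcal G(\zeta)=0\ \text{ on }[0,1],\qquad
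\mathcal G(\zeta)=\frac{2(\omega J^{1-\gamma})'}{1+\zeta+2s\zeta'}-\frac{2\omega'}{(1+\zeta)^{N-1}} .
\end{equation}

\subsection{Contraction argument for the series}

\begin{prop}\label{prop_series}
After multiplying $Z$ by a small positive constant, there are $Z_k\in X$, with $Z_1=Z$ and $\sum_k\|Z_k\|_X<+\infty$, such that for $|A|<1$ the function
\begin{equation}\label{series}
\zeta^A(t)=\sum_{k\ge1}z^kZ_k,\qquad z=Ae^{-e_0t},
\end{equation}
solves \eqref{lag} for $t\ge0$.
\end{prop}
\begin{proof}
Carrying out the differentiation in \eqref{lag}, we get
\begin{equation}\label{structure}
\mathcal G(\zeta)=\omega'F_1(\zeta,s\zeta')+\omega\zeta'F_2(\zeta,s\zeta')+s\omega\zeta''F_3(\zeta,s\zeta'),
\end{equation}
where the $F_j$ are analytic near $(0,0)$ and $F_1(0,0)=0$. The linear part of $\mathcal G$ is
\[
-2(\gamma-1)\big(\omega(N\zeta+2s\zeta')\big)'-2\omega'(\zeta+2s\zeta')+2(N-1)\omega'\zeta=\cL\zeta .
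\]
We write $\mathcal G=\cL+\mathcal R$.

For a Banach space $Y$, let $\ell^1(Y)$ be the space of series $\sum_{k\ge1}z^ky_k$ with the norm $\sum\|y_k\|_Y$. The space $\ell^1(C[0,1])$ is a Banach algebra, and the maps sending $\zeta$ to $\zeta$, $\zeta'$ and $s\omega\zeta''$ are bounded from $\ell^1(X)$ into it. By \eqref{structure}, $\mathcal R$ maps a small ball of $\ell^1(X)$ into $\ell^1(C[0,1])$, and
\[
\|\mathcal R(\zeta)-\mathcal R(\tilde\zeta)\|_{\ell^1(C[0,1])}\lesssim\big(\|\zeta\|_{\ell^1(X)}+\|\tilde\zeta\|_{\ell^1(X)}\big)\|\zeta-\tilde\zeta\|_{\ell^1(X)}.
\]
Let $\mathcal R(\zeta)_k$ denote the coefficient of $z^k$. Then $\mathcal R(\zeta)_1=0$. By Lemma \ref{lem_L}, if $\|Z\|_X$ is small, the map
\[
\zeta\mapsto zZ-\sum_{k\ge2}z^k(\cL+k^2e_0^2)^{-1}\mathcal R(\zeta)_k
\]
is a contraction of the ball of radius $2\|Z\|_X$ in $\ell^1(X)$. Since $\partial_t^2z^k=k^2e_0^2z^k$, its fixed point solves \eqref{lag}.
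\end{proof}

This normalization of $Z$, and hence of $\cY$, is fixed from now on.

\subsection{Extension across the vacuum boundary}

\begin{prop}\label{prop_flow}
There exist $A_0>0$ and regular flows $(w^A,u^A)$ on $[0,+\infty)$, for $|A|\le A_0$, which are radial, equal $(w,0)$ outside $B_2$, and depend on $(A,t)$ only through $z=Ae^{-e_0t}$. The solutions $S^A=(\rho^A,u^A)$, with $\rho^A=(w^A)_+^p$, have mass $M_*$ and energy $E_*$. They satisfy \eqref{reg} with $L\lesssim|z|$, and
\begin{equation}\label{small}
\|w^A-w\|_{L^\infty}+\|\rho^A-Q\|_{L^\infty}+\|u^A\|_{W^{1,\infty}}+\|V_{\rho^A}-w^A-\mu\|_{W^{1,\infty}}\lesssim|z| .
\end{equation}
Furthermore, $W(\rho^A)-W_*$ has the sign of $A$, and
\begin{equation}\label{match}
\int(\rho^A-Q)g_\cY-e_0\int\rho^Au^A\cdot\cY=2e_0^2\,z\int Q|\cY|^2+o(z)\quad\text{as }z\to0,
\end{equation}
where the left side is continuous in $z$.
\end{prop}
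\begin{proof}
Extend $\zeta=\zeta^A$ by \eqref{ext}. For $|A|\le\frac12$, the functions $\zeta$, $\partial_t\zeta$ and $\partial_t^2\zeta$ are $O(|z|)$ in $X$ and in $C^3[1,3]$. For small $A_0$, the map $\Psi(t,x)=x(1+\zeta(t,|x|^2))$ is therefore a $C^1$ diffeomorphism of $\R^N$, equal to the identity outside $B_2$. Define
\[
u^A\circ\Psi=\partial_t\Psi,\qquad w^A\circ\Psi=wJ^{1-\gamma}.
\]
These functions are $C^1$, because $s\omega\zeta''$ tends to zero at $s=0$ and on both sides of $s=1$. The first equation in \eqref{reg} follows from $\partial_tJ=J(\dv u^A)\circ\Psi$.

Since $\rho^A\circ\Psi=Q/J$, the mass enclosed by each sphere is preserved by $\Psi$. Newton's theorem gives $\nabla V_{\rho^A}\circ\Psi=(1+\zeta)^{1-N}\nabla w$. Hence the second equation in \eqref{reg} holds with
\[
f\circ\Psi=x\big(\partial_t^2\zeta+\mathcal G(\zeta)\big).
\]
By \eqref{structure}, the function in parentheses is continuous in $s$. It vanishes outside $[1,3]$, and on $[1,3]$ its derivative is $O(|z|)$. As $s-1\lesssim\omega_-$ there, we get $|f|\lesssim|z|(w^A)_-$.

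The first three bounds in \eqref{small} are immediate. The last one follows from the second equation in \eqref{reg}, because $V_{\rho^A}-w^A=\mu$ outside $B_2$. The energy of the classical solution $S^A$ is constant and tends to $E_*$.

Finally, $\Psi=x+z\cY+O(z^2)$ and $\partial_t\Psi=-e_0z\cY+O(z^2)$. For any $C^1$ function $\varphi$, a change of variables gives
\[
\int(\rho^A-Q)\varphi=z\int Q\,\cY\cdot\nabla\varphi+o(z),\qquad\int\rho^Au^A\cdot\cY=-e_0z\int Q|\cY|^2+o(z).
\]
With $\varphi=g_\cY$ and \eqref{gY}, this is \eqref{match}. With $\varphi=V_Q$, it gives $W(\rho^A)-W_*=z\int Q\,\cY\cdot\nabla w+o(z)$. The last integral is positive because $Z\le0$, so it suffices to decrease $A_0$.
\end{proof}

\section{Modulation}

When $d$ is small, we fix the center of the solution by an orthogonality condition. The distance to the star is then controlled by $d$ and by the excess energy.

\begin{lemma}\label{lem_mod}
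There exists $\delta_0>0$ with the following property. Let $(\rho,u)$ be a normalized weak solution with $E\le E_*+\varepsilon$ and $|d|\le\delta_0$ on an interval $I$, where $0\le\varepsilon\le\delta_0$. Then there is $y\in C^1(I;\R^N)$ such that the translated pair $(\rho,u)(t,\cdot+y(t))$, again denoted by $(\rho,u)$, satisfies
\begin{equation}\label{mod}
\int\rho\,\Xi=0,\qquad\cD_0\lesssim\varepsilon+d^2,\qquad|y'|\lesssim\int_{|x|\ge2}\rho|u| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa>0$ be small. By \eqref{KU} and Lemma \ref{lem_cc}, if $\delta_0$ is small then for each $t$ there is $y_0$ with $W(\rho(t,\cdot+y_0)-Q)\le\kappa^2$. The distance between any two such points tends to zero with $\kappa$.

The function $\Theta(t,y)=\int\rho(t,x)\Xi(x-y)\,dx$ is $C^1$, by \eqref{weak1} and \eqref{weak2}. For $|y|\le1$ we have $\int Q(x)\Xi(x-y)\,dx=-M_*y$, so
\[
\Theta(t,y_0+y)=-M_*y+O(\kappa)\qquad\text{in }C^1(\overline{B_1}).
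\]
Thus $\Theta(t,\cdot)$ has a unique zero $y(t)$ within distance $1$ of $y_0$, and $|y(t)-y_0|\lesssim\kappa$. This zero does not depend on the choice of $y_0$. By Lemma \ref{lem_cont}, the same $y_0$ can be used at nearby times, with $2\kappa$ in place of $\kappa$. The implicit function theorem shows that $y$ is $C^1$. In the translated variables, since $\Pi=0$,
\[
\Big(\int\rho\nabla\Xi\Big)y'=\int\rho\,(\nabla\Xi-\mathrm{Id})u .
\]
The matrix on the left is $M_*\mathrm{Id}+O(\kappa)$, and $\nabla\Xi=\mathrm{Id}$ in $B_2$. This proves the bound on $y'$.

Let $\sigma=\rho-Q$. We have $W(\sigma)\lesssim\kappa^2$, so $\cD_0$ is small by \eqref{D0}. By \eqref{gY}, the bounded function $g_\Xi+\beta V_Q$ is constant in $B_2$. Using $\int\sigma=0$ and \eqref{dist}, we get
\[
\int\sigma g_\Xi=-\beta\int\sigma V_Q+O(\cD_0)=\beta\big(d+W(\sigma)\big)+O(\cD_0)=O(|d|+\cD_0).
\]
Lemma \ref{lem_coerc} with $\xi=\Xi$ and \eqref{D0} now give $\cD_0\lesssim\varepsilon+d^2+\cD_0^2$. The last term is absorbed by the left side.
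\end{proof}

\section{Convergence to the star above the ground state}

In this section $W>W_*$, and the second moment
\[
F(t)=\frac12\int|x|^2\rho(t)
\]
is finite at some time. Let $\varphi_R=|x|^2/(1+|x|^2/R^2)$. Then $|\nabla\varphi_R|\le2\varphi_R^{1/2}$, and $D^2\varphi_R$ is bounded uniformly in $R$. By \eqref{weak1}, $(\int\rho\varphi_R)^{1/2}$ is locally Lipschitz uniformly in $R$, so $F$ is locally bounded. Testing with $\varphi_R$ and $\nabla\varphi_R$ and letting $R\to+\infty$, we obtain the virial identities
\begin{equation}\label{virial}
F'=\int\rho u\cdot x,\qquad F''=2K+N(\gamma-1)(U-\theta W).
\end{equation}
We use the concavity argument that \cite{DR,CFR} apply to the variance of Schr\"odinger solutions.

\begin{prop}\label{prop_above}
Let $(\rho,u)$ be a normalized weak solution on $I$ with finite second moment, such that $E\le E_*$ and $d<0$ on $I$.
\begin{enumerate}
\item[(i)] Let $I=[0,+\infty)$. If $N=3$, assume also that $\limsup_{t\to+\infty}W\le4W_*$. Then $d(t)\to0$ as $t\to+\infty$.
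\item[(ii)] If $I=\R$, then $N=3$ and $\sup_tW>4W_*$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\lambda=W/W_*>1$. By \eqref{sharp}, $U\ge U_*\lambda^{1/\theta}$. By \eqref{poh}, $(N-2)E_*=\beta U_*$. For $N\ge4$, \eqref{virial} therefore gives
\[
F''=(N-2)E-(N-4)K-\beta U\le-\beta U_*(\lambda^{1/\theta}-1).
\]
For $N=3$ we have $3(\gamma-1)=1/\theta$, and
\[
F''=2E+W-\Big(2-\frac1\theta\Big)U\le W_*\,j(\lambda),\qquad j(\lambda)=2(\theta-1)+\lambda-(2\theta-1)\lambda^{1/\theta}.
\]
The function $j$ is convex and $j(1)=0$. We claim that $j(4)<0$. With $\tau=1/\theta\in(\frac35,1)$, this means that
\[
\log(2-\tau)+\tau\log4-\log(2+2\tau)>0.
\]
The left side vanishes at $\tau=\frac12$ and at $\tau=1$, and it is strictly concave in between, which proves the claim. Hence $j(\lambda)\le-c(\lambda-1)$ on $[1,\lambda_1]$ for some $\lambda_1>4$.

Under the assumptions of (i), we thus have
\begin{equation}\label{concave}
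F''\le-c\min\{|d|,W_*\}<0
\end{equation}
for almost every large $t$. Since $F\ge0$, it follows that $F'\ge0$ for large $t$, and then that $\min\{|d|,W_*\}$ is integrable at $+\infty$. This function is uniformly continuous by Lemma \ref{lem_cont}, so it tends to zero. If the conclusion of (ii) failed, \eqref{concave} would hold on all of $\R$, which is impossible for a nonnegative function.
\end{proof}

\section{Convergence to the star below the ground state}

\subsection{A virial inequality on expanding balls}

Let $\phi$ be the radial function with $\phi(0)=\phi'(0)=0$ and $\phi''(r)=\eta(r)$. It is convex, $\phi\le|x|^2/2$ with equality in $B_2$, and $D^2\phi$ is bounded and Lipschitz. For $\Lambda\ge1$, let $\Phi=\Lambda^2\phi(\cdot/\Lambda)$ and
\[
\cV(t)=\int\rho\Big[\Phi\Big(\frac xt\Big)+\nabla\Phi\Big(\frac xt\Big)\cdot\Big(u-\frac xt\Big)\Big]dx,\qquad t\ge1 .
\]
By convexity, the bracket is at most $\Phi(u)\le|u|^2/2$. Also, $|\nabla\Phi(b)|^2+|\Phi(b)-b\cdot\nabla\Phi(b)|\lesssim\min\{|b|^2,\Lambda^2\}$. Hence
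\begin{equation}\label{Vbounds}
-K-C\int\rho\min\Big\{\frac{|x|^2}{t^2},\Lambda^2\Big\}\le\cV\le K .
\end{equation}

\begin{lemma}\label{lem_vir}
There exist $m_0,\Lambda_0,c,C>0$ with the following property. Let $(\rho,u)$ be a normalized weak solution on $[t_1,t_3]$, with $t_1\ge1$, such that $d\ge0$ and $E\le E_*+d/2$. Suppose that $\Lambda\ge\Lambda_0$ and
\begin{equation}\label{tight}
\int_{|x|\ge\Lambda t_1/2}\rho(t_1)\le\frac{m_0}2 .
\end{equation}
Then, for almost every $t\in[t_1,t_3]$,
\begin{equation}\label{vir}
t\,\cV'(t)\ge\int_{|x|\le\Lambda t}\Big(\rho\Big|u-\frac xt\Big|^2+c\,d(t)\rho^\gamma\Big)dx-\frac C{\Lambda t}.
\end{equation}
Moreover, $\int_{|x|\le\Lambda t}\rho^\gamma\ge c$ whenever $d(t)\le W_*/2$.
\end{lemma}
\begin{proof}
\emph{Step 1. The exterior mass.} Define $m_0$ by $(m_0/M_*)^{2-\theta\gamma}=1/N$. By \eqref{KU}, $K+U\le U_*-d/2$. Fix $t$ and let $R=\Lambda t$. Testing \eqref{weak1} on $[t_1,t]$ with $1-\eta(4|x|/R)$, we get
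\[
\int_{|x|\ge R}\rho(t)\le\frac{m_0}2+\frac{C(t-t_1)}R\le m_0,
\]
provided $\Lambda_0$ is large.

Let $k=(U/U_*)^{\theta-1}$, so that $1-k\gtrsim d$. We apply \eqref{sharp} to $\rho\one_\Omega$ and use \eqref{poh}. This gives
\begin{equation}\label{sets}
(N-2)W(\rho\one_\Omega)\le
\begin{cases}
Nk\int_\Omega P(\rho)&\text{for every measurable }\Omega,\\[2pt]
\int_\Omega P(\rho)&\text{if }\Omega\subset\{|x|\ge R\}.
\end{cases}
\end{equation}
It also gives $W(\rho\one_{|x|\ge R})\le W_*/3$. If $W(\rho)\ge W_*/2$, then $W(\rho\one_{B_R})\gtrsim1$ by the triangle inequality, and the last assertion of the lemma follows from \eqref{sharp}.

\emph{Step 2. The gravitational term.} The functions $\Phi(b)-b\cdot\nabla\Phi(b)$ and $\nabla\Phi(b)$, with $b=x/t$, are admissible in \eqref{weak1} and \eqref{weak2}. They give
\begin{equation}\label{Vprime}
t\cV'=\int\rho\,D^2\phi\Big(\frac xR\Big)(u-b,u-b)+\int P(\rho)\,\Delta\phi\Big(\frac xR\Big)-\frac{N-2}2\iint G(x-x')\,q\,\rho(x)\rho(x'),
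\end{equation}
where $q=q(x,x')$ is the average of $D^2\phi(\cdot/R)(e,e)$ over the segment from $x'$ to $x$, and $e=(x-x')/|x-x'|$.

Let $\chi_1(x)=\eta(2|x|/R)$ and $\chi_2(x)=\Delta\phi(x/R)-N\chi_1(x)$. The matrix $D^2\phi(x/R)-\chi_1\mathrm{Id}$ is nonnegative and has trace $\chi_2$. Hence $\chi_2\ge0$ and $D^2\phi(x/R)\le(\chi_1+\chi_2)\mathrm{Id}$. Note also that $\chi_1=1$ and $\chi_2=0$ in $B_R$. Both functions have Lipschitz constant $O(1/R)$, so
\[
q(x,x')\le\sum_{i=1,2}\min\{\chi_i(x),\chi_i(x')\}+\frac{C|x-x'|}R .
\]
Since $|x|G(x)\lesssim1+G(x)$, the last term contributes $O(1/R)$ to \eqref{Vprime}. By the layer-cake formula and \eqref{sets}, the other two terms contribute at most
\[
(N-2)\sum_{i=1,2}\int_0^{+\infty}W(\rho\one_{\chi_i>\tau})\,d\tau\le\int(Nk\chi_1+\chi_2)P(\rho).
\]
The pressure term in \eqref{Vprime} equals $\int(N\chi_1+\chi_2)P(\rho)$. Therefore
\[
t\cV'\ge\int_{B_R}\rho|u-b|^2+N(1-k)\int\chi_1P(\rho)-\frac CR,
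\]
which proves \eqref{vir}.
\end{proof}

\subsection{Dispersion}

\begin{prop}\label{prop_disp}
Let $\delta>0$, and let $(\rho,u)$ be a normalized weak solution on $[0,+\infty)$ such that $d\ge\delta$ and $E\le E_*+\delta/2$ for all large $t$. Then $(\rho,u)$ disperses. If, in addition, $F(0)<+\infty$ and $E$ is nonincreasing, then \eqref{rate} holds.
\end{prop}
\begin{proof}
Fix a large $t_1$. Condition \eqref{tight} holds for all large $\Lambda$. We divide \eqref{vir} by $t$, integrate over $[t_1,+\infty)$, and use $\cV\le K\le U_*$. This gives \eqref{disperse} for large $\Lambda$, hence for every $\Lambda$.

For the rate we use the pseudo-conformal energy, as in Chemin \cite{Chemin}. Let $K_1=\frac12\int\rho|u-x/t|^2$ and
\[
\mathcal P=K_1+U-W=E-\frac{F'}t+\frac F{t^2}.
\]
Let $k=(U/U_*)^{\theta-1}$ and $\tau=\min\{2,N(\gamma-1)\}$. For large $t$ we have $k\le1-c\delta$, and $\theta W\le kU$ by \eqref{sharp}. Hence $(1-1/\theta)(K_1+U)\le\mathcal P\le K_1+U$. Since $E$ is nonincreasing, \eqref{virial} gives, in the sense of distributions,
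\[
t\mathcal P'\le-2K_1-N(\gamma-1)(U-\theta W)\le-\tau(1-k)\mathcal P .
\]
It follows first that $\mathcal P$, and thus $k$, decays like a negative power of $t$. Then $k/t$ is integrable, and the same inequality gives $\mathcal P=O(t^{-\tau})$.
\end{proof}

\subsection{The one-pass theorem}

\begin{prop}\label{onepass}
For every $\delta_1\in(0,W_*/2]$ there is $\delta\in(0,\frac12\min\{\delta_1,1\})$ with the following property. If $(\rho,u)$ is a normalized weak solution with $E\le E_*+\delta^2$, then there are no times $t_1<t_2<t_3$ such that
\[
d(t_1)\le\delta,\qquad d(t_2)\ge\delta_1,\qquad d(t_3)\le\delta .
\]
\end{prop}
\begin{proof}
Suppose that such times exist. Since $d$ is continuous, we can choose them so that
\[
d(t_1)=d(t_3)=\delta,\quad d(t_2)=\delta_1,\quad d\ge\delta\ \text{ on }[t_1,t_3],\quad d\le\delta_1\ \text{ on }[t_1,t_2].
\]
We translate time so that
\[
t_1=1/\delta,
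\]
and space so that the center given by Lemma \ref{lem_mod} at time $t_1$ is the origin. By \eqref{mod} and \eqref{dist},
\[
K(t_1)+K(t_3)+\int_{|x|\ge2}\rho(t_1)\lesssim\delta^2 .
\]
Let $\Lambda\ge\Lambda_0$. The bounds \eqref{Vbounds} give
\begin{equation}\label{upper}
\cV(t_3)-\cV(t_1)\le C\Lambda^2\delta^2 .
\end{equation}
For small $\delta$, Lemma \ref{lem_vir} applies on $[t_1,t_3]$, and it yields
\[
\cV(t_3)-\cV(t_1)\ge c\int_{t_1}^{t_2}d(t)\,\frac{dt}t-\frac{C\delta}\Lambda .
\]

We claim that the last integral is at least $c_1\delta$, where $c_1>0$ depends only on $\delta_1$. If $t_2\ge2t_1$, it is at least $\delta\log2$. Suppose that $t_2<2t_1$. By Lemma \ref{lem_cont}, there is $\ell=\ell(\delta_1)>0$ such that $t_2-\ell\ge t_1$ and $d\ge\delta_1/2$ on $[t_2-\ell,t_2]$. The integral is then at least $\ell\delta_1/(4t_1)=\ell\delta_1\delta/4$, and the claim is proved.

Comparing with \eqref{upper}, we find $c\,c_1\le C/\Lambda+C\Lambda^2\delta$. This is false if we choose first $\Lambda$ large and then $\delta$ small, depending only on $\delta_1$.
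\end{proof}

\section{Estimates on trapped solutions}

We now show that a solution which stays near the star follows one of the solutions $S^A$, up to an error determined by its excess energy.

\begin{prop}\label{prop_trap}
There exists $\delta_*\in(0,W_*/2]$ with the following property. Let $(\rho,u)$ be a normalized weak solution with $E\le E_*+\varepsilon$ and $|d|\le\delta_*$ on $[0,+\infty)$, where $0\le\varepsilon\le\delta_*$. Translate it by the path $y$ of Lemma \ref{lem_mod}. Then there is $A$, with $|A|\le A_0$, such that the quantity $\cD$ associated with the flow $(w^A,u^A)$ satisfies
\[
\cD(t)+|y'(t)|\lesssim\varepsilon\qquad\text{for all }t\ge0 .
\]
\end{prop}
\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to zero with $\delta_*$, uniformly in $t$ and in the solution. We write $(\bar w,\bar u)=(w^A,u^A)$, $z=Ae^{-e_0t}$, and
\[
\alpha_1=\int\sigma g_\cY,\qquad\alpha_2=\int(\rho u-\bar\rho\bar u)\cdot\cY,\qquad\alpha_\pm=\alpha_1\pm e_0\alpha_2 .
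\]

\emph{Step 1. Choice of $A$.} By \eqref{mod}, $\cD_0=o(1)$. Hence $\int(\rho-Q)g_\cY-e_0\int\rho u\cdot\cY=o(1)$. By \eqref{match} and the intermediate value theorem, there is $A=o(1)$ such that
\[
\alpha_-(0)=0 .
\]
From \eqref{defJ}, \eqref{D0} and \eqref{small} we get
\begin{equation}\label{Jlimit}
\cJ=-E_*+O(|z|).
\end{equation}
Since $W(\sigma)=o(1)$ and $\cD=E+\cJ+W(\sigma)$, it follows that
\[
D:=\sup_{t\ge0}\cD(t)=o(1).
\]
By \eqref{mod}, \eqref{dist} and the radial symmetry of $\bar\rho$,
\begin{equation}\label{yprime}
\int\sigma\,\Xi=0,\qquad|y'|\lesssim\cD .
\end{equation}
The translation adds the term $-\int\rho\,y'\cdot\nabla\varphi$ to the right side of \eqref{weak1}, and the term $-\int\rho u\cdot(y'\cdot\nabla\xi)$ to that of \eqref{weak2}. These terms are $O(\cD\|\nabla\varphi\|_{L^\infty})$ and $O(\cD\|\nabla\xi\|_{L^\infty})$.

\emph{Step 2. The relative energy.} By \eqref{small}, the test functions in \eqref{defJ} have gradients $O(|z|)$. Therefore \eqref{dJ} gives $|\cJ'|\lesssim|z|\cD$, also for the translated solution. Integrating from $t$ to $+\infty$ and using \eqref{Jlimit}, we obtain
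\begin{equation}\label{Hbound}
\cH(t)=E(t)+\cJ(t)\le\varepsilon+C|A|D .
\end{equation}

\emph{Step 3. Differential inequalities for $\alpha_\pm$.} Let $\mathcal E=D+|A|D^{1/2}$. We claim that
\begin{equation}\label{ode}
\alpha_1'=e_0^2\alpha_2+O(\mathcal E),\qquad\alpha_2'=\alpha_1+O(\mathcal E).
\end{equation}
By \eqref{weak1},
\[
\alpha_1'-e_0^2\alpha_2=\int(\rho v+\sigma\bar u)\cdot(\nabla g_\cY-e_0^2\cY)+O(\cD).
\]
By \eqref{gY} and \eqref{small}, $|\nabla g_\cY-e_0^2\cY|\lesssim\bar w_-+|z|$. The first equation in \eqref{ode} now follows from \eqref{dist}.

For the second equation, we apply \eqref{weak2} with $\xi=\cY$ to both solutions and subtract. We use the exact identities
\begin{align*}
\rho u\otimes u-\bar\rho\bar u\otimes\bar u&=\rho v\otimes v+\rho(v\otimes\bar u+\bar u\otimes v)+\sigma\,\bar u\otimes\bar u,\\
P(\rho)-P(\bar\rho)&=(\gamma-1)\big(h(\rho\,|\,\bar w)+\bar w\sigma\big),\\
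\Gamma(\rho;\cY)-\Gamma(\bar\rho;\cY)&=\Gamma(\sigma;\cY)+\iint\nabla G(x-x')\cdot(\cY(x)-\cY(x'))\sigma(x)\bar\rho(x') .
\end{align*}
By \eqref{dist} and \eqref{small}, the first line is $O(\mathcal E)$ in $L^1$. The terms $h(\rho\,|\,\bar w)$ and $\Gamma(\sigma;\cY)$ contribute $O(\cD)$. In the two remaining terms, replacing $(\bar w,\bar\rho)$ by $(w,Q)$ costs $O(|z|\|\sigma\|_{L^1})$. What is left is
\[
\int\sigma\Big((\gamma-1)w\dv\cY+\cY\cdot\nabla w-G*\dv(Q\cY)\Big),
\]
which equals $\alpha_1$ by \eqref{gxi}. This proves \eqref{ode}.

Thus $\alpha_\pm'=\pm e_0\alpha_\pm+O(\mathcal E)$. We integrate the equation for $\alpha_-$ from $t=0$, where it vanishes. We integrate the equation for $\alpha_+$ from $+\infty$, which is possible because $\alpha_+$ is bounded. The result is
\begin{equation}\label{alphabound}
|\alpha_1|\le|\alpha_+|+|\alpha_-|\lesssim\mathcal E=o(1)D^{1/2}.
\end{equation}

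\emph{Step 4. Closure.} Lemma \ref{lem_coerc} with $\xi=\cY$, together with \eqref{yprime}, gives $c\,\cD\le\cH+C\alpha_1^2$. By \eqref{Hbound} and \eqref{alphabound}, $cD\le\varepsilon+o(1)D$. Hence $D\lesssim\varepsilon$ if $\delta_*$ is small. The bound on $y'$ follows from \eqref{yprime}.
\end{proof}

\section{Closure of the main theorems}

We define
\[
\cQ^+=S^{A_0},\qquad\cQ^-=S^{-A_0}.
\]
Since $S^A(t)$ depends only on $Ae^{-e_0t}$, we have $S^0=\cQ$ and
\begin{equation}\label{shift}
S^A(t)=\cQ^\pm\Big(t+\frac1{e_0}\log\frac{A_0}{|A|}\Big)\qquad\text{if }0<\pm A\le A_0 .
\end{equation}

We will use the following observation. Let $(\rho,u)$ be a normalized weak solution with $E\le E_*$, and suppose that $d(t_0)=0$. By \eqref{sharp}, $U(t_0)\ge U_*$. Then \eqref{KU} forces $K(t_0)=0$ and $U(t_0)=U_*$, so $\rho(t_0)$ is a translate of $Q$. By Corollary \ref{wsu}, the solution is a translate of $\cQ$ at all times. Since $d$ is continuous, we conclude that
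\begin{equation}\label{sign}
\text{either $(\rho,u)$ is a translate of $\cQ$, or $d$ never vanishes and has a constant sign.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{special}]
The first item and the signs of $W(\rho^\pm)-W_*$ are contained in Proposition \ref{prop_flow}.

Consider an extension of $\cQ^-$ to $\R$ with $E\le E_*$. Apply Proposition \ref{onepass} with $\delta_1=\min\{d(0),W_*/2\}$. Since $d(t)\to0$ as $t\to+\infty$, we must have $d(t)>\delta$ for all $t<0$. Proposition \ref{prop_disp}, applied to the time-reversed solution, gives dispersion backward in time.

An extension of $\cQ^+$ to $\R$ with $E\le E_*$ has finite second moment, and $d<0$ by \eqref{sign}. The last item therefore follows from Proposition \ref{prop_above}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Let $\delta_*$ be given by Proposition \ref{prop_trap}, let $\delta$ be given by Proposition \ref{onepass} with $\delta_1=\delta_*$, and set $\varepsilon_*=\delta^2$. Note that $\varepsilon_*\le\min\{\delta/2,\delta_*\}$.

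If $d\ge\delta$ for all large $t$, the solution disperses by Proposition \ref{prop_disp}. Otherwise $d(t_n)<\delta$ along an increasing sequence $t_n\to+\infty$, and Proposition \ref{onepass} shows that $d<\delta_*$ on $[t_1,+\infty)$. This proves (i). Part (ii) follows from Proposition \ref{prop_trap}, \eqref{dist} and \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By Remark \ref{re_norm}, we may assume that the solution is normalized and that $E\le E_*$. The case $\MW(0)=1$ follows from \eqref{sign}. In the other two cases, $d$ has a constant sign.

If $d>0$ and the solution does not disperse, then $0<d\le\delta_*$ for large $t$, by Theorem \ref{near}(i). Suppose instead that $d<0$, that the second moment is finite, and that either $N\ge4$ or $\limsup W\le4W_*$. Then $d\to0$ by Proposition \ref{prop_above}(i).

In both situations, after a time translation, Proposition \ref{prop_trap} applies with $\varepsilon=0$. So $y$ is constant, and the translated solution equals $S^A$ for $t\ge0$. By Proposition \ref{prop_flow}, $A$ has the sign of $-d$. By \eqref{shift}, the solution agrees for large times with a translate of $\cQ^-$ if $d>0$, and with a translate of $\cQ^+$ if $d<0$. Corollary \ref{wsu} extends the equality to all times at which both are defined.
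\end{proof}

\section{Appendix}

\subsection{Compactness of optimizing sequences}

\begin{proof}[Proof of Lemma \ref{lem_cc}]
It is enough to prove the claim along a subsequence. By Lemma \ref{lem_split}, $\|G_\kappa*\rho_k\|_{L^\infty}$ is bounded below for some $\kappa>0$. After translations, we may thus assume that $\rho_k\rightharpoonup\rho\neq0$ weakly in $L^\gamma$. Choose $R_k\to+\infty$ so slowly that $\rho_k'=\rho_k\one_{B_{R_k}}$ satisfies $M(\rho_k')\to M(\rho)$. The sequence $\rho_k'$ is then tight and converges weakly to $\rho$. Hence $G_\kappa*(\rho_k'-\rho)\to0$ uniformly for each $\kappa$, and $W(\rho_k'-\rho)\to0$ by Lemma \ref{lem_split}.

The remainder $\rho_k''=\rho_k-\rho_k'$ tends weakly to zero in $\dot H^{-1}$, so $W(\rho)+W(\rho_k'')\to W_*$. Write $U(\rho)=bU_*$, with $0<b\le1$. Then $\limsup U(\rho_k'')\le(1-b)U_*$, and \eqref{sharp} gives
\[
1\le\Big(\frac{M(\rho)}{M_*}\Big)^{2-\theta\gamma}b^\theta+(1-b)^\theta .
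\]
Since $\theta>1$, this forces $b=1$ and $M(\rho)=M_*$. Therefore $W(\rho_k'')\to0$, and $\rho$ is an optimizer in \eqref{sharp} with the same mass and internal energy as $Q$. It is thus a translate of $Q$.
\end{proof}

\subsection{Rotating stars at the threshold}

\begin{proof}[Proof of Proposition \ref{rot}]
\emph{Step 1. A family of rotating stars.} The construction is classical (see, for instance, Jang and Makino \cite{JM}). We repeat it because we need continuity in $\gamma$ up to $\gamma=4/3$, that is, $p=3$. Let $w_3$ be the solution $w$ of \eqref{LE} for $p=3$. In the space of continuous functions on $\overline{B_2}$ that are even and symmetric about the $x_3$-axis, consider the equation
\begin{equation}\label{rotstar}
v(x)=w_3(0)+\frac{\Omega^2}2(x_1^2+x_2^2)+\int_{B_2}\big(G(x-x')-G(x')\big)v_+^p(x')\,dx' .
\end{equation}
It holds for $(p,\Omega,v)=(3,0,w_3)$. At this point, the linearization in $v$ is $\phi\mapsto\phi-T\phi+(T\phi)(0)$, which is a compact perturbation of the identity.

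Let $\phi$ be in its kernel. The spherical mean of $\phi$ is a regular solution of $-\Delta\phi=a\phi$ that vanishes at the origin, so it is zero. Hence $(T\phi)(0)=0$ and $\phi=T\phi$. By Lemma \ref{lem_T}, $\phi$ is odd, so $\phi=0$.

The implicit function theorem gives solutions $v$ of \eqref{rotstar} that depend continuously on $(p,\Omega)$ near $(3,0)$ and are negative near $\partial B_2$. The pairs
\[
\rho=v_+^p\one_{B_2},\qquad u=\Omega\,(-x_2,x_1,0)
\]
are steady classical solutions of \eqref{EP} with $\Pi=0$. By local uniqueness, $\Omega=0$ gives a rescaled Lane--Emden star.

\emph{Step 2. Crossing the threshold.} For a steady solution, \eqref{virial} gives
\[
E=(4-3\gamma)U-K .
\]
Fix a small $\Omega_0>0$. If $\gamma<4/3$ is close enough to $4/3$, then $E<0$, and so $\ME<0$, at $\Omega=\Omega_0$. Fix such a $\gamma$. As $\Omega\to0$ we have $\MW\to1$. A steady rotating star does not disperse, and it is not one of $\cQ$, $\cQ^\pm$ up to symmetries. Theorem \ref{class} therefore shows that $\ME>1$ for all small $\Omega>0$. By continuity, $\ME=1$ for some $\Omega\in(0,\Omega_0)$. For this star, Theorem \ref{class} leaves only the possibility $\MW>4$.
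\end{proof}

\end{document}
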